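# The linear arithmetic fundamental lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the linear arithmetic fundamental lemma for $GL_{2n}$ for all $n$ and all spherical Hecke functions, over every non-archimedean local field. This includes the biquadratic and non-basic cases. We also prove the Guo–Jacquet fundamental lemma and its biquadratic variant for the whole spherical Hecke algebra.

## 1. Introduction

### 1.1. Statements

Let $F$ be a non-archimedean local field of any characteristic, with integers $O$, uniformizer $\pi$, valuation $v$ and residue field $\mathbb F_q$. Let $E_1,E_2$ be separable quadratic field extensions of $F$, with $E_1$ unramified. Put $E_0=F\times F$, and let $E_3\subset E_1\otimes E_2$ be the fixed algebra of $\sigma_1\otimes\sigma_2$.

We write $[\Lambda:\Lambda']$ for the relative $O$-length of two lattices. We regard elements of the spherical Hecke algebra $\mathcal H$ of $GL_{2n}(F)$ as functions $f(\Lambda,\Lambda')$ of the relative position of two lattices. Its unit is $\mathbf 1$. A function has *degree* $c$ if it is supported on $[\Lambda':\Lambda]=c$.

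Our definitions are those of Li–Mihatsch [LM]. Let $\beta:(E_1,E_2)\to M_{2n}(F)$ and $\alpha:(E_0,E_3)\to M_{2n}(F)$ be regular semisimple pairs of embeddings. The centralizer $L$ of such a pair is étale of degree $n$. Let $\Gamma\subset L^\times$ be generated by uniformizers of its factors. With $\Lambda_i$ running over $O_{E_i}$-lattices, put

$$\operatorname{Orb}(\beta,f)=\sum_{(\Lambda_1,\Lambda_2)\bmod\Gamma}f(\Lambda_1,\Lambda_2),\qquad \operatorname{Orb}(\alpha,f,s)=\sum_{(\Lambda_0,\Lambda_3)\bmod\Gamma}f(\Lambda_0,\Lambda_3)(-1)^aq^{s(b-a)/2}.$$

Here $\Lambda_0=\Lambda_0^+\oplus\Lambda_0^-$, $a=[\Lambda_3:O_{E_3}\Lambda_0^+]$ and $b=[\Lambda_3:O_{E_3}\Lambda_0^-]$. Let $\partial\operatorname{Orb}(\alpha,f)$ be the derivative at $s=0$, divided by $\log q$.

Now let $\mathbb X$ be a strict $\pi$-divisible $O$-module over $\overline{\mathbb F}_q$ of dimension one and height $2n$. A regular semisimple pair $\beta:(E_1,E_2)\to\operatorname{End}^0(\mathbb X)$ defines cycles $Z(\beta_1),Z(\beta_2)$ on the Rapoport–Zink space $\mathcal M$ of $\mathbb X$. Let $\operatorname{Int}(\beta,f)$ be their intersection number through the Hecke correspondence of $f$, taken modulo $\Gamma$ [LM, Def. 3.9]. Put $\bar\beta=(\beta_1,\beta_2\circ\sigma_2)$.

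**Theorem A (linear AFL).** *Let $\alpha$ match the regular semisimple pair $\beta:(E_1,E_2)\to\operatorname{End}^0(\mathbb X)$. For every $f\in\mathcal H$,*

$$\partial\operatorname{Orb}(\alpha,f)=\begin{cases}\operatorname{Int}(\beta,f)&\text{if $E_2$ is ramified},\\ \operatorname{Int}(\beta,f)+\operatorname{Int}(\bar\beta,f)&\text{if $E_2$ is unramified}.\end{cases}$$

**Theorem B (fundamental lemma).** *Let $\alpha$ be regular semisimple and $f\in\mathcal H$. If $\alpha$ matches $\beta:(E_1,E_2)\to M_{2n}(F)$, then $\operatorname{Orb}(\alpha,f,0)=\operatorname{Orb}(\beta,f)$. If there is no such $\beta$, then $\operatorname{Orb}(\alpha,f,0)=0$.*

**The two terms in Theorem A.** Suppose $E_2$ is unramified. Each cycle then lies on the components of $\mathcal M$ of one height parity, and $\sigma_2$ switches the parity of $Z(\beta_2)$. For homogeneous $f$, one of the two terms therefore vanishes trivially. So Theorem A says that $\partial\operatorname{Orb}(\alpha,f)=\operatorname{Int}(\beta,f)$ whenever the parities are compatible with the degree of $f$.

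This condition is automatic in the Lubin–Tate setting of [HL]. It has to be added to [LM, Conj. 1.1 and 3.10], because the vanishing asserted without proof in [LM, Rmk. 3.11(3)] fails for this normalization of $s$. Indeed, replacing $\alpha_3$ by $\alpha_3\circ\sigma_3$ leaves $\operatorname{Orb}(\alpha,f,s)$ unchanged and replaces the matching pair $\beta$ by $\bar\beta$. Already for $n=1$ and $f=\mathbf 1$, exactly one of the two intersection numbers is nonzero.

### 1.2. Previous results

The linear AFL was conjectured by W. Zhang and Q. Li (see [Li1]) as the local identity behind a Gross–Zagier formula in higher dimension. Howard–Li [HL] formulated the biquadratic case $E_1\not\cong E_2$, and [LM] the non-basic case.

* The AFL was known for $n=1$ [Li1, HL], and for $n=2$ with $f=\mathbf 1$ [Li2, Li3]. Li–Mihatsch reduced the general case to connected $\mathbb X$, assuming Theorem B. To my knowledge the connected case was open for every $n\ge3$, even for $f=\mathbf 1$.
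* Theorem B was known for $f=\mathbf 1$ with $E_1\cong E_2$ [Guo], and for $n=1$ [HL]. In the biquadratic case with $f=\mathbf 1$, it was known for $n=2$ and for special orbits [Li3].
* Li [Li1] and Howard–Li [HL] expressed the intersection number as an integral of an inverse resultant. The open problem was to identify this integral with a derivative.

### 1.3. Method

In §3 we show that $\partial\operatorname{Orb}$ is an integral transform of the central values $\operatorname{Orb}(\,\cdot\,,f,0)$, with the inverse resultant as kernel. Together with the formula of Li and Howard–Li (§6), this shows that the fundamental lemma implies the arithmetic fundamental lemma.

In §4 we prove Theorem B for $f=\mathbf 1$ by induction, using moments of random modules of large rank. The use of surjection moments comes from the Cohen–Lenstra literature [FW, Wo].

In §5 we pass to all of $\mathcal H$ using the Fourier transform on $M_{2n}$. The Poisson summation argument there is modelled on Waldspurger's [Wa]; see also [Zh]. Fourier transforms are used for other fundamental lemmas in [BP, MW].

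## 2. Preliminaries

### 2.1. Invariants

Write $O_{E_1}=O[\zeta]$ and $O_{E_2}=O[\xi]$. Then $\varpi=\zeta\otimes\xi+\bar\zeta\otimes\bar\xi$ generates $O_{E_3}$. Put
$$x(T)=(T-\varpi)(T-\bar\varpi)=T^2-tT+t'\in O[T].$$

Let $(A,B)$ be either the *twisted* pair $(E_1,E_2)$ or the *split* pair $(E_0,E_3)$. In the split case, $\zeta,\xi$ denote the generators $(1,0)$ and $\varpi$. In the free product $\mathcal A=O_A*_OO_B$ put
$$w=\zeta\xi+\bar\xi\bar\zeta,\qquad z=\zeta\xi-\xi\zeta .$$
By [HL, Prop. 2.4.2], $w$ is central, $za=\bar az$ for $a\in O_A\cup O_B$, and $z^2=x(w)$. Since $\zeta-\bar\zeta$ is a unit, $\mathcal A=O_A[w]\oplus O_A[w]z$.

The *invariant* of a pair on $V=F^{2n}$ is the characteristic polynomial $\delta\in F[T]$ of $w$ on the rank $n$ free $A$-module $V$. It differs from the invariant of [HL, LM] by the substitution $w\mapsto(w-\bar\varpi)/(\varpi-\bar\varpi)$. So two pairs match exactly when they have the same $\delta$. A pair is regular semisimple exactly when $\delta$ is *regular*, that is, separable and prime to $x$. Put
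$$L=F[T]/(\delta),\qquad \kappa(\delta)=v(\operatorname{Res}(\delta,x)).$$

We write $\operatorname{Orb}^{\rm tw}(\delta,f)$ and $\operatorname{Orb}^{\rm sp}(\delta,f,s)$ for the orbital integrals, omitting $s$ when it is $0$. The first is zero if no twisted pair has invariant $\delta$.

We use three known facts. Our normalization of $\delta$ absorbs the discriminant factors of [LM].

**(F1)** [LM, Props. 2.3, 2.5] Over any field, a regular $\delta$ is the invariant of at most one conjugacy class of pairs in $M_{2n}$. It occurs exactly when the quaternion algebra $\mathcal A\otimes_{O[w]}L$ is split.

Thus every regular $\delta$ occurs on the split side. Over $F$, it occurs on the twisted side exactly when each irreducible factor has even $\kappa$. The invariant of a regular semisimple pair in a division algebra is irreducible with odd $\kappa$.

**(F2)** [LM, Thm. 2.12] Let $\delta^0\delta^1$ be regular, and let $\sum_if_i^0\otimes f_i^1$ be the partial Satake transform of $f$. On both sides, and for all $s$ on the split side,
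$$\operatorname{Orb}(\delta^0\delta^1,f)=|\operatorname{Res}(\delta^0,\delta^1)|^{-1}\sum_i\operatorname{Orb}(\delta^0,f_i^0)\operatorname{Orb}(\delta^1,f_i^1).$$

**(F3)** [LM, Props. 4.1, 4.2] Let $N,M$ be $\mathcal A$-stable lattices, of possibly different ranks, with $\delta_N\delta_M$ regular. Then
$$\#\operatorname{Hom}_{\mathcal A}(N,M[1/\pi]/M)=|\operatorname{Res}(\delta_N,\delta_M)|^{-1}.$$

### 2.2. An integration formula

Let $W=\operatorname{Hom}_F(A^n,B^n)$, with its lattice $W(O)$ and its action of $H=GL_n(A)\times GL_n(B)$. The bases $(1,\zeta)$ and $(1,\xi)$ identify $W$ with $M_{2n}(F)$. Let $G$ and $K$ correspond to $GL_{2n}(F)$ and $GL_{2n}(O)$.

Each $g\in G$ defines a pair on $B^n$, with invariant $\delta_g$, and lattices $gO_A^n$ and $O_B^n$. Put $f(g)=f(gO_A^n,O_B^n)$. Let $\Omega(g)$ be $1$ on the twisted side and the sign $(-1)^a$ of these lattices on the split side.

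Additive measures give integral matrices volume one. Put $v_n=\operatorname{vol}GL_n(O)$ and
$$d^*g=\frac{|\det g|^{-2n}\,dg}{\operatorname{vol}GL_n(O_A)\,\operatorname{vol}GL_n(O_B)}.$$

On the split side write $g=(g_1,g_2)$ with $g_i\in M_n(E_3)$. On the dense open subset of $G$ where $g_1$ is invertible, which contains the regular locus, we have uniquely
$$g=g_3\cdot(h,\ \varpi-X),\qquad g_3\in GL_n(E_3),\quad h\in GL_n(F),\quad X\in M_n(F).\tag{2.1}$$
Here $\delta_g$ is the characteristic polynomial $\delta_X$ of $X$. From $g_1^{-1}g_2=h^{-1}\varpi-h^{-1}X$ we get
$$|\det g|^{-2n}dg=d^\times g_3\,d^\times h\,dX,\tag{2.2}$$
where $d^\times$ denotes the Haar measure agreeing with the additive measure on invertible integral matrices.

**Lemma 2.1.** *There is a measure $\mu_n$ on the regular polynomials, with positive locally constant density and the same for both sides, such that*
$$\int_Gf(g)\Omega(g)\theta(\delta_g)\,d^*g=\int\operatorname{Orb}(\delta,f)\,\theta(\delta)\,d\mu_n(\delta)$$
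*for every measurable $\theta$ that is bounded on bounded sets. Moreover, $\operatorname{Orb}(\delta,f)$ is locally constant in regular $\delta$.*

*Proof.* The two pairs $(O_A,O_B)$ become isomorphic over $O_{E_1}$, compatibly with $w$. Explicitly, if $\lambda\in O_{E_1}$ denotes the scalar $\zeta$, the isomorphism sends $\zeta$ to $(\lambda,\bar\lambda)$ and $\lambda\xi+\bar\lambda\bar\xi$ to $\varpi$.

By (2.1), the map $g\mapsto\delta_g$ is therefore smooth on the regular locus on both sides. Its fibres are $H$-orbits with stabilizer $L^\times$. This gives local constancy.

Take integral invariant volume forms $\omega_G,\omega_H$, and the form $\omega_L$ on $L^\times$ defined by the basis $1,w,\dots,w^{n-1}$. Then $\omega_G=j(\delta)\,(\omega_H/\omega_L)\wedge d\delta$ for a nowhere vanishing algebraic function $j$. Fubini's theorem and (F1) give the formula with
$$d\mu_n=|j(\delta)|\operatorname{vol}(O_L^\times,|\omega_L|)^{-1}d\delta .$$
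The isomorphism over $O_{E_1}$ shows that the two functions $j$ differ by a unit. ∎

## 3. The derivative as a resultant integral

This section concerns only the split side. Take $V=E_3^n$ and $V^+=F^n$. A matrix $X\in M_n(F)$ gives the complement $V^-=(\varpi-X)F^n$, and hence a pair with invariant $\delta_X$. For lattices $R,S\subset F^n$ and $\Lambda\subset V$, put
$$\Lambda_X(R,S)=R\oplus(\varpi-X)S,\qquad \Psi_f(\Lambda)=\sum_{\Lambda_3}f(\Lambda,\Lambda_3)(-1)^{[\Lambda_3:O_{E_3}^n]}.$$
The function $\Psi=\Psi_f$ is $GL_n(F)$-invariant and does not depend on $X$.

For $\Lambda_0=\Lambda_X(R,S)$ we have $a\equiv[\Lambda_3:O_{E_3}^n]\pmod 2$ and $b-a=2[R:S]+\kappa(\delta_X)$. Hence
$$\operatorname{Orb}^{\rm sp}(\delta_X,f,s)=\sum_{(R,S)\bmod\Gamma}\Psi(\Lambda_X(R,S))\,q^{s([R:S]+\kappa(\delta_X)/2)}.\tag{3.1}$$

There is an $e\geq 0$, depending only on $f$, such that $\Psi(\Lambda)\ne0$ implies $\pi^e\varpi\Lambda\subset\Lambda$. Since $\varpi(\varpi-X)=-x(X)+(\varpi-X)(t-X)$, we get
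$$\Psi(\Lambda_X(R,S))\ne0\ \Longrightarrow\ \pi^eXS\subset S\ \text{ and }\ \pi^ex(X)S\subset R.\tag{3.2}$$

**Lemma 3.1.** *Suppose $x(X)$ is invertible and $\kappa=v(\det x(X))$ is odd. On every orbit of $GL(V^+)$ or of $GL(V^-)$ in the set of all lattices of $V$, the function $\Psi_f$ has finite support and sum zero.*

*Proof.* We treat $GL(V^-)$. Exchanging $V^+$ and $V^-$ preserves $\kappa$ and changes $\Psi_f$ at most by a global sign, so the other case follows.

A lattice $\Lambda$ is determined by $R=\Lambda\cap V^+$, $R'=\operatorname{pr}_+\Lambda$, the lattice $\operatorname{pr}_-\Lambda$, and a surjection $\operatorname{pr}_-\Lambda\to R'/R$. Hence the $GL(V^-)$-orbits are the nonempty fibres of $\Lambda\mapsto(R,R')$.

First let $f=\mathbf 1$, and fix $R\subset R'$. The $O_{E_3}$-lattices with $\Lambda\cap V^+\supset R$ and $\operatorname{pr}_+\Lambda\subset R'$ are those satisfying
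$$O_{E_3}R\subset\Lambda\subset R^\natural:=\{y:\ \operatorname{pr}_+y\in R',\ \operatorname{pr}_+(\varpi y)\in R'\}.$$
On $V=F^n\oplus\varpi F^n$, the map $y\mapsto(\operatorname{pr}_+y,\operatorname{pr}_+\varpi y)$ has matrix $\begin{pmatrix}1&X\\X&tX-t'\end{pmatrix}$, with determinant $\pm\det x(X)$. So $[R^\natural:O_{E_3}R]=2[R':R]+\kappa$ is odd.

A finite $O_{E_3}$-module is isomorphic to its dual, so it has as many submodules of length $j$ as of colength $j$. The signed count of the lattices above is therefore zero. Induction on $[R':R]$ shows that the sum over each fibre is zero.

For general $f$ we have $\Psi_f(h\Lambda)=\sum_{\Lambda'}f(\Lambda,\Lambda')\Psi_{\mathbf 1}(h\Lambda')$, a finite sum. Now integrate over $h\in GL(V^-)$. ∎

In particular, $\operatorname{Orb}^{\rm sp}(\delta,f)=0$ when $\kappa(\delta)$ is odd.

**Theorem 3.2.** *Let $\delta$ be regular and irreducible with $\kappa(\delta)$ odd. Let $d_L$ be the residue degree of $L/F$. For every $f\in\mathcal H$,*
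$$\partial\operatorname{Orb}(\delta,f)=d_L\int\frac{\operatorname{Orb}^{\rm sp}(\delta',f)}{|\operatorname{Res}(\delta,\delta')|}\,d\mu_n(\delta').$$

*Proof.* Call the integral $I$. Choose $\gamma\in M_n(F)$ with characteristic polynomial $\delta$. Put $P=O^n$ and
$$\varphi(X)=\sum_R\Psi(\Lambda_X(R,P)),\qquad\varphi^{\rm abs}(X)=\sum_R|\Psi(\Lambda_X(R,P))|.$$
By (2.2), $\varphi^{\rm abs}$ is integrable, and by (3.2) its support is bounded.

By Lemma 3.1, both $\varphi$ and $\operatorname{Orb}^{\rm sp}(\,\cdot\,,f)$ vanish where $\kappa$ is odd, in particular for invariants near $\delta$. Since $\delta$ is irreducible, $\operatorname{Res}(\delta,\delta')$ vanishes only at $\delta'=\delta$. So Lemma 2.1 and (2.2) give the absolutely convergent expression
$$I=v_n^{-1}\int_{M_n(F)}\varphi(X)\,|\operatorname{Res}(\delta,\delta_X)|^{-1}dX .$$

*Step 1: unfolding the resultant.* The linear map $\psi\mapsto\psi X-\gamma\psi$ of $M_n(F)$ has determinant $\pm\operatorname{Res}(\delta,\delta_X)$. Hence
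$$I=v_n^{-1}\iint\varphi(X)\,1_{M_n(O)}(\psi X-\gamma\psi)\,dX\,d\psi,\tag{3.3}$$
again with absolute convergence.

For invertible $\psi$ put $S=\psi P$ and $\psi X\psi^{-1}=\gamma+Y$. The condition in (3.3) becomes $Y\in\operatorname{Hom}(S,P)$. This set has volume $|\det\psi|^{-n}$, while the set of $\psi$ with $\psi P=S$ has volume $v_n|\det\psi|^n$. Writing $\mathbb E$ for the average, we obtain
$$I=\sum_S\ \mathbb E_{Y\in\operatorname{Hom}(S,P)}\sum_R\Psi(\Lambda_{\gamma+Y}(R,S)).$$

From now on $V^-=(\varpi-\gamma)F^n$. Every lattice $\Lambda\subset V$ has the form $\Lambda_{\gamma+Y}(R,S)$. Here $R=\Lambda\cap V^+$ and $S$ are determined by $\Lambda$, the map $Y$ is determined modulo $\operatorname{Hom}(S,R)$, and $\operatorname{pr}_+\Lambda=R+YS$. Therefore
$$I=\sum_S\Big(\sum_{\Lambda:\ S(\Lambda)=S}\Psi(\Lambda)\,\omega(\Lambda)\Big),\qquad \omega(\Lambda)=\begin{cases}q^{-n[R+P:R]}&\text{if }\operatorname{pr}_+\Lambda\subset R+P,\\0&\text{otherwise.}\end{cases}\tag{3.4}$$

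The weight $\omega$ is constant on $GL(V^-)$-orbits, so summing along these orbits would give zero. However, the double sum need not converge absolutely. We now compute the effect of the rearrangement.

*Step 2: isolating the divergence.* Call $\Lambda$ *graded* if $\Lambda=\Lambda_\gamma(R,S)$. For $m\in\mathbb Z$ put
$$\epsilon_m(\Lambda)=\Psi(\Lambda)\Big(\omega(\Lambda)-1\big(\Lambda\text{ graded and }[S:P]\ge m\big)\Big).$$
We claim that $\sum_\Lambda|\epsilon_m(\Lambda)|<\infty$.

For each $j$, the unfolding of Step 1 gives
$$\sum_{\Lambda:\ S\subset\pi^{-j}P}|\Psi(\Lambda)|\,\omega(\Lambda)\le v_n^{-1}\operatorname{vol}(\pi^{-j}M_n(O))\int\varphi^{\rm abs}<\infty.$$
Since $L$ is a field, there are finitely many graded $\Lambda$ modulo $\pi^{\mathbb Z}$ with $\Psi(\Lambda)\neq0$. For each of them, $\epsilon_m(\pi^i\Lambda)$ vanishes for $i\ll0$ and decays geometrically as $i\to+\infty$. So it suffices to show that the non-graded $\Lambda$ with $\Psi(\Lambda)\omega(\Lambda)\ne0$ all satisfy $S\subset\pi^{-j}P$ for a single $j$.

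Suppose not. Then there is a sequence of such lattices $\Lambda_{\gamma+Y_i}(R_i,\psi_iP)$ with $Y_i\psi_i\in M_n(O)$ and $\psi_i=\pi^{-a_i}\psi_i'$, where $\|\psi'_i\|=1$ and $a_i\to\infty$. By (3.2), the matrices $X_i=\psi_i^{-1}(\gamma+Y_i)\psi_i$ are bounded. Along a subsequence, $X_i\to X$ and $\psi_i'\to\psi'\ne0$, with $\psi'X=\gamma\psi'$.

The image of $\psi'$ is $\gamma$-stable and $\delta$ is irreducible, so $\psi'$ is invertible. Then $X$ is conjugate to $\gamma$, so $x(X)$ is invertible. By (3.2), for large $i$,
$$R_i\supset\pi^{e-a_i}\psi_i'\,x(X_i)P\supset P\supset Y_i\psi_iP .$$
The $i$-th lattice is thus graded, a contradiction. This proves the claim.

*Step 3: summing in two ways.* Write $\Psi(R,S)=\Psi(\Lambda_\gamma(R,S))$. By Lemma 3.1, $\sum_R\Psi(R,S)=0$ and $\sum_S\Psi(R,S)=0$.

Summing $\epsilon_m$ first with $S$ fixed gives $\sum\epsilon_m=I$, by (3.4). Summing first along $GL(V^-)$-orbits kills the term $\Psi\omega$, by Lemma 3.1. Hence
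$$I=-\sum_R\sum_S\Psi(R,S)\,1_{[S:P]\ge m}=\sum_{R,S}\Psi(R,S)\big(1_{[R:P]\ge m}-1_{[S:P]\ge m}\big),$$
and the last sum is finite.

Add these identities for $m=0,\dots,d_L-1$. A generator of $\Gamma$ shifts $[\,\cdot:P]$ by $\pm d_L$, so
$$d_LI=\sum_{(R,S)\bmod\Gamma}\Psi(R,S)\sum_{m\in\mathbb Z}\big(1_{[R:P]\ge m}-1_{[S:P]\ge m}\big)=\sum_{(R,S)\bmod\Gamma}\Psi(R,S)\,[R:S].$$
By (3.1) and the vanishing of the central value, this is $\partial\operatorname{Orb}(\delta,f)$. ∎

## 4. The fundamental lemma for the unit

We treat both sides at once. The ring $C=\mathcal A/z\mathcal A=O_A\otimes O_B$ is a product of discrete valuation rings. For a finitely generated $\mathcal A$-module $N$, put $r(N)=\operatorname{length}_O(N/zN)$ and
$$\operatorname{wt}(N)=\begin{cases}u^{r(N)}&\text{on the twisted side},\\(-1)^{\operatorname{length}(N/zN)^-}u^{r(N)}&\text{on the split side}.\end{cases}$$
Here $u$ is a formal variable and $u^\infty=0$.

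Let $K_m$ be the set $K$ for rank $m$. For $g\in K_m$, let $N_g$ be the resulting $\mathcal A$-module $O_B^m$. We have $z^2=x(w)$, and on the split side $O_{E_3}N_g^+=N_g^+\oplus zN_g^+$. Hence
$$\operatorname{wt}(N_g)=\Omega(g)\,u^{\kappa(\delta_g)}.\tag{4.1}$$

**Lemma 4.1.** *On each side there is $Z(u)\in\mathbb R[[u]]^\times$ such that, for every finite $\mathcal A$-module $Q$, coefficientwise*
$$\lim_{m\to\infty}\int_{K_m}\operatorname{wt}(N_g)\,\#\operatorname{Surj}_{\mathcal A}(N_g,Q)\,d^*g=Z(u)\operatorname{wt}(Q).$$

*Proof.* We may replace $d^*g$ by $dg$, since their ratio on $K_m$ has a nonzero limit.

*Step 1: linearization.* Let $\tilde g\in M_m(C)$ have columns $\zeta\otimes g(e_i)-1\otimes g(\zeta e_i)\in O_A\otimes O_B^m=C^m$. The map $g\mapsto\tilde g$ is an $O$-linear isomorphism $W(O)\to M_m(C)$.

Fix an $O_B$-linear surjection $\psi:O_B^m\to Q$. Let $D$ be the kernel of the map $C^m\to Q$, $a\otimes y\mapsto a\psi(y)$. Then $\psi g$ is $O_A$-linear exactly when all columns of $\tilde g$ lie in $D$.

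We have $C^m/CD\cong Q/zQ$. Indeed, the composite $C^m\to Q/zQ$ is $C$-linear and kills $D$. Conversely, if $\psi(y')=\zeta\psi(y)$, then $d=\zeta\otimes y-1\otimes y'$ lies in $D$, and $\xi d$ maps to $z\psi(y)$. The same argument with $Q=N_g$ and $\psi=\mathrm{id}$ gives $N_g/zN_g\cong\operatorname{coker}\tilde g$.

There are $(1+o(1))|Q|^m$ choices of $\psi$, and all columns lie in $D$ with probability $|Q|^{-m}$. Let $\mathbb E_D$ denote expectation for independent uniform columns in $D$. It remains to prove, uniformly in $\psi$, that
$$\mathbb E_D\big[\operatorname{wt}(\operatorname{coker}\tilde g)\,1_{K_m}(g)\big]\longrightarrow Z(u)\operatorname{wt}(Q).\tag{4.2}$$

*Step 2: without the invertibility condition.* Let $D'\subset C^m$ be any $O$-lattice whose index is bounded independently of $m$. We claim that, uniformly in $D'$,
$$\mathbb E_{D'}[\operatorname{wt}(\operatorname{coker}\tilde g)]=Z_0(u)\operatorname{wt}(C^m/CD')+o(1),\tag{4.3}$$
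where
$$Z_0(u)=\prod_{\mathfrak m}\prod_{i\ge1}\frac{1-|C/\mathfrak m|^{-i}}{1-\operatorname{wt}(C/\mathfrak m)\,|C/\mathfrak m|^{-i}}$$
and $\mathfrak m$ runs over the maximal ideals of $C$.

The weight is multiplicative in exact sequences of $C$-modules, so we may assume $CD'=C^m$. The lattice $D'$ contains a $C$-submodule of bounded index. In a suitable basis we therefore have $D'=D''\oplus C^{m-\rho}$, where $\rho$ is bounded and $D''$ generates $C^\rho$ over $C$.

With probability $1-o(1)$, the first $\rho$ rows of $\tilde g$ define a surjection $C^m\to C^\rho$. Then $\operatorname{coker}\tilde g$ is the cokernel of the remaining rows restricted to the kernel of that surjection. This restriction is a uniform square matrix of size $m-\rho$. Over a discrete valuation ring with $q'$ residue classes, the integral of $U^{\operatorname{val}\det}$ over integral $l\times l$ matrices is $\prod_{i=1}^l(1-q'^{-i})/(1-Uq'^{-i})$. This gives (4.3).

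*Step 3: imposing invertibility.* Möbius inversion over subspaces $\Xi\subset\operatorname{Hom}_O(O_B^m,\mathbb F_q)$ gives
$$1_{K_m}(g)=\sum_\Xi(-1)^jq^{j(j-1)/2}\,1(\Xi g=0),\qquad j=\dim\Xi.$$
Put $D_\Xi=D\cap(O_A\otimes\Xi^\perp)$. The left side of (4.2) equals
$$\sum_\Xi(-1)^jq^{j(j-1)/2}\,|D/D_\Xi|^{-m}\,\mathbb E_{D_\Xi}[\operatorname{wt}(\operatorname{coker}\tilde g)].\tag{4.4}$$

Let $U=\ker\psi$, and let $j_0\le\operatorname{length}Q$ be the dimension of the subspace of $\Xi$ that kills $U$. The lattice $D$ contains $O_A\otimes U$, and it contains elements $\zeta\otimes y-1\otimes y'$ with $y$ arbitrary. Hence $|D/D_\Xi|\ge q^{2(j-j_0)+j_0}$.

Up to a constant depending only on $Q$, the number of $\Xi$ with given $(j,j_0)$ is at most $q^{2m(j-j_0)}/|GL_{j-j_0}(\mathbb F_q)|$. Their contribution to each coefficient of (4.4) is therefore at most a constant times
$$q^{-mj_0}\,q^{j(j-1)/2}/|GL_{j-j_0}(\mathbb F_q)|.$$
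This is summable in $j$, uniformly in $m$. So we may fix $j$ and discard the terms with $j_0>0$.

Call $\Xi$, with basis $\lambda_1,\dots,\lambda_j$, *generic* if the $2j$ functionals $\lambda_i$ and $\lambda_i\circ\xi$ are independent on $U$. For random $\lambda_i$, each nontrivial relation holds with probability at most $|Q|q^{-m}$. The proportion of generic $\Xi$ thus tends to one.

For generic $\Xi$ we have $|D/D_\Xi|=q^{2j}$ and $D=D_\Xi+O_A\otimes U$. We also have $U=O_B(U\cap\Xi^\perp)$. To see this, given $y\in U$, choose $y_1\in U\cap\Xi^\perp$ with $\lambda_i(\xi y_1)=\lambda_i(y)$ for all $i$; then $y-\xi y_1\in U\cap\Xi^\perp$. Consequently $CD_\Xi=CD$. By (4.3), the sum (4.4) tends to
$$\operatorname{wt}(Q)\,Z_0(u)\sum_{j\ge0}\frac{(-1)^jq^{j(j-1)/2}}{|GL_j(\mathbb F_q)|}=\operatorname{wt}(Q)\,Z_0(u)\prod_{i\ge1}(1-q^{-i}).\qquad∎$$

**Theorem 4.2.** *For every regular $\delta$, $\operatorname{Orb}^{\rm tw}(\delta,\mathbf 1)=\operatorname{Orb}^{\rm sp}(\delta,\mathbf 1)$.*

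*Proof.* Both sides are counts of $\mathcal A$-stable lattices, with signs $\Omega$, and both vanish unless $\delta\in O[T]$. For $\delta\in O[T]$ we use induction on $\kappa=\kappa(\delta)\ge0$, for all degrees simultaneously. By (F2) we may assume $\delta$ irreducible. If $\kappa$ is odd, both sides vanish by (F1) and Lemma 3.1.

Suppose $\kappa=0$, and put $O_\delta=O[T]/(\delta)$. Then $x(w)$ is a unit of $O_\delta$, hence a norm from the étale extension $O_A\otimes O_\delta$. So $\mathcal A/(\delta(w))\cong M_2(O_\delta)$. Both sides count the $O_\delta$-lattices in $L$ modulo $\Gamma$, with all signs $+1$.

Now let $\kappa>0$ be even. The operator $z$ is invertible and topologically nilpotent on $V$. It permutes the set $\mathcal L$ of $\mathcal A$-stable lattices. On the split side it replaces $a$ by $\kappa-a$, so it preserves signs. Since $z^2=x(w)\in L^\times$,
$$v_L(x(w))\operatorname{Orb}(\delta,\mathbf 1)=2\sum_{M'\in\mathcal L/z^{\mathbb Z}}\Omega(M').\tag{4.5}$$

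Fix $M\in\mathcal L$, chosen on the split side so that $M^-=zM^+$. The lattices $M'\supset M$ with $zM'\not\supset M$ represent the finite set $\mathcal L/z^{\mathbb Z}$. Since $[M':zM']=\kappa$, they are exactly the $M'\supset M$ with $r(M'/M)<\kappa$.

For $Q=M'/M$ on the split side, our choice of $M$ gives $(Q/zQ)^-=M'^-/zM'^+$. So the sign of $\operatorname{wt}(Q)$ is $\Omega(M')$. On both sides, the sum in (4.5) is therefore $\mathcal P(1)$, where
$$\mathcal P(u)=\sum_{Q\subset V/M\text{ finite},\ r(Q)<\kappa}\operatorname{wt}(Q)$$
is a polynomial of degree less than $\kappa$.

Sort the homomorphisms $N_g\to V/M$ by their image $Q$, which satisfies $r(Q)\le r(N_g)$. By (F3), (4.1), and Lemmas 2.1 and 4.1,
$$Z(u)\mathcal P(u)\equiv\lim_{m\to\infty}\int_{\kappa(\delta')<\kappa}\frac{\operatorname{Orb}(\delta',\mathbf 1)\,u^{\kappa(\delta')}}{|\operatorname{Res}(\delta,\delta')|}\,d\mu_m(\delta')\pmod{u^\kappa}.$$
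Taking $Q=0$ in Lemma 4.1 gives the same formula for $Z(u)$, without the resultant. By induction, these integrals are the same on the two sides. Since $Z(u)$ is invertible, the two polynomials $\mathcal P$ agree modulo $u^\kappa$, so they are equal. ∎

## 5. The whole Hecke algebra

### 5.1. Orbital integrals on $W$

Put $\Delta_g(T)=\det(g)\,\delta_g(T)$. On the split side, (2.1) shows that $\Delta_g(T)=\det_F\big((T-\varpi)g_1,\ g_2\big)$. By base change, $g\mapsto\Delta_g$ is a polynomial map on $W$ on both sides. Call $\Delta$ *regular* if it is a nonzero multiple of a regular $\delta$, and *elliptic* if $\delta$ is also irreducible.

Let $H^1\subset H$ be the subgroup preserving $\det$. By (F1), each nonempty regular fibre of $\Delta$ is a single $H^1$-orbit, with stabilizer $L^\times$.

On the split side let $\eta=\eta_{E_1/F}\circ N_{E_3/F}$, viewed as a character of $H$ through the determinant of $GL_n(E_3)$. Then $\Omega(g)=\eta(\det g_1)$. On the twisted side let $\eta=1$. For a Schwartz function $\Phi$ on $W$ and regular $\Delta$, put
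$$\mathcal O(\Delta,\Phi)=\Omega(g)\int_{H^1/L^\times}\Phi(hg)\eta(h)\,dh\qquad(\Delta_g=\Delta),$$
and put $\mathcal O(\Delta,\Phi)=0$ if no such $g$ exists. This is locally constant in $\Delta$. Functions on the two sides *match* if these integrals agree for all regular $\Delta$.

Suppose $\Phi$ is spherical, meaning bi-invariant under $GL_{2n}(O)$. Let $\Phi_c\in\mathcal H$ be its part of degree $c$. The integral points of $H$ can multiply $\det$ by any unit. So, giving the integral points of $H^1$ and $O_L^\times$ volume one,
$$\mathcal O(\lambda\delta,\Phi)=\operatorname{Orb}(\delta,\Phi_{v(\lambda)}).$$
Theorem B thus says that every $f\in\mathcal H$ matches itself.

Suppose for the moment that $E_1\cong E_2=E$, so $\varpi=(\varpi_1,\varpi_2)\in F\times F$. On the split side write $g$ as a block matrix $(g_{ij})$. Then
$$\Delta_g(T)=\text{unit}\cdot\det\begin{pmatrix}(T-\varpi_1)g_{11}&g_{12}\\(T-\varpi_2)g_{21}&g_{22}\end{pmatrix},\qquad\Omega(g)=(-1)^{v(\det g_{11}g_{21})}.\tag{5.1}$$
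On the twisted side write $g=g_++g_-\sigma$ with $g_\pm\in M_n(E)$. Over $E$ this becomes the block matrix $\begin{pmatrix}g_+&g_-\\\bar g_-&\bar g_+\end{pmatrix}$. In particular, $v(\Delta_g(\varpi_1))$ and $v(\Delta_g(\varpi_2))$ are even on the twisted side.

**Lemma 5.1.** *If a regular $\Delta$ does not occur on the twisted side, then $\mathcal O^{\rm sp}(\Delta,\Phi)=0$ for all spherical $\Phi$.*

*Proof.* If $\delta$ does not occur, use (F1), (F2) and Lemma 3.1.

Otherwise $\Delta=\lambda\Delta_g$ for a twisted $g$ and some $\lambda\notin N(E_1^\times)N(E_2^\times)$. Then $E_2$ is unramified and $v(\Delta(\varpi_1))$ is odd. By (5.1), transposition preserves $\Delta_g$, $\Phi$ and $d^*g$. It multiplies $\Omega(g)$ by $(-1)^{v(\det g_{12}g_{21})}=(-1)^{v(\Delta_g(\varpi_1))}$. By Lemma 2.1, the orbital integral equals its own negative. ∎

**Lemma 5.2.** *If $E_2$ is unramified, then $1_{W(O)}$ matches itself.*

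*Proof.* By Lemma 5.1 we may assume that $\Delta$ comes from a twisted $g$. Put $i=v(\det g_+)$ and $j=v(\det g_-)$. Let $T_l$ be the Hecke operator for $GL_n$ given by sublattices of colength $l$, and let $\vee$ denote inversion.

The twisted integral counts pairs of $O_E$-lattices with $g_+\Lambda\subset\Lambda'$ and $g_-\sigma\Lambda\subset\Lambda'$, of $O_E$-colengths $i$ and $j$. This is the twisted orbital integral of $T_i^\vee*T_j$ on $GL_n(E)$ at $g_+^{-1}g_-$.

The split integral counts quadruples of lattices with four inclusions, one for each block. By (5.1), it is the orbital integral on $GL_n(F)$, at $g_{11}^{-1}g_{12}g_{22}^{-1}g_{21}$, of
$$\Big(\sum_l(-1)^lT_l*T_{2i-l}\Big)^\vee*\Big(\sum_l(-1)^lT_l*T_{2j-l}\Big).$$
This element is regular semisimple, and it is a norm of $g_+^{-1}g_-$ because the invariants agree.

The Satake transform of $\sum_lT_lU^l$ is $\prod_k(1-q^{(n-1)/2}x_kU)^{-1}$. Multiplying its values at $U$ and $-U$ shows that the displayed function is the base change of $T_i^\vee*T_j$. The base change fundamental lemma says that the twisted orbital integral of a spherical function equals the orbital integral of its base change at the norm. It is proved in [AC, Ch. 1, Thm. 4.5], and in positive characteristic in [HeL]. ∎

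### 5.2. The Fourier transform

Equip $O_A^n$ with the perfect pairing given by the $\zeta$-coefficient of $\sum a_ia_i'$, and $O_B^n$ likewise. Let $g^t$ denote the adjoint. The map $g\mapsto g^{-t}$ preserves $\delta_g$, and $h\mapsto h^{-t}$ is an automorphism of $H^1$ preserving $\eta$. Let $\hat\Phi$ be the Fourier transform for the pairing $\operatorname{tr}(y^tg)$, an additive character, and the self-dual measure.

**Proposition 5.3.** *If $f\in\mathcal H$ matches itself, then so does $\hat f$.*

*Proof.* *Step 1: globalization.* Choose a global field $k$, totally complex if of characteristic zero, with a completion $k_{v_0}=F$. Choose separable quadratic extensions $k_1=k(\zeta)$ and $k_2=k(\xi)$ such that $\zeta,\xi$ generate $O_{E_1},O_{E_2}$ at $v_0$. The objects $W$, $H^1$ and $\Delta$ on both sides are then defined over $k$. The character $\eta$ and the local factors $\Omega_v$ are defined using $\eta_{k_1/k}$, and $\prod_v\Omega_v(g)=1$ for regular rational $g$.

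Fix a nontrivial character of $\mathbb A/k$. Its conductor at $v_0$ changes $\hat f$ only by a scalar and a power of $\pi$ in the argument, which does not affect matching.

At a place where $k_1$ or $k_2$ splits, $\eta$ is trivial. There is then a linear isomorphism $\iota:W_v^{\rm tw}\to W_v^{\rm sp}$ that intertwines the groups and preserves $\Delta$. If $k_1$ splits, use the isomorphism in the proof of Lemma 2.1. If $k_2$ splits, transpose first. In either case, correct the determinant by an element of $H$. The contragredient $y\mapsto\iota(y^{-t})^{-t}$ has the same properties.

Let $\Sigma_\infty$ be the set of archimedean places or, for a function field, one place split in $k_1$. Choose a finite set $\Sigma$, disjoint from $\Sigma_\infty\cup\{v_0\}$, containing a place $v_1$ split in $k_1$. Call all remaining places *good*. Take $\Sigma$ so large that at good places $\zeta$ and $\xi$ generate étale $O_v$-algebras and the character has conductor $O_v$. At a good place, $1_{W(O_v)}$ is self-dual. It matches itself, by means of $\iota$ or by Lemma 5.2.

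*Step 2: choices at $\Sigma$, made once and for all.* For $v\in\Sigma$ choose a nonzero test function $\Phi_v^{\rm tw}\ge0$ with compact support in the regular locus, and in the elliptic locus if $v=v_1$. On the split side, $\Delta$ is a surjective submersion over the regular invariants. So there is a matching $\Phi_v^{\rm sp}$ with the same support conditions.

Some regular orbital integral of $\hat\Phi_v^{\rm tw}$ is nonzero. Otherwise $\int\hat\Phi_v^{\rm tw}|\det|^s$ would vanish for all $s>0$. But by the Godement–Jacquet functional equation [GJ], this integral is a nonzero gamma factor times $\int\Phi_v^{\rm tw}|\det|^{-s-2n}>0$.

Choose a nonempty open set $U_v$ of regular elements of $W_v^{\rm tw}$ on which
$$a_v=\mathcal O^{\rm tw}(\Delta_y,\hat\Phi_v^{\rm tw})\ne0\quad\text{and}\quad a_v'=\mathcal O^{\rm sp}(\Delta_y,\hat\Phi_v^{\rm sp})$$
are constant.

*Step 3: the remaining choices.* Let $y_0\in W^{\rm tw}(F)$ be regular. By strong approximation, choose $y\in W^{\rm tw}(k)$ that is close to $y_0$, lies in $U_v$ for $v\in\Sigma$, and is integral at all good places. Require also that $y$ be elliptic at one good place split in $k_1$. Then $\Delta_y$ is elliptic over $k$.

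On both sides take $\Phi_{v_0}=f$, and $\Phi_v=1_{W(O_v)}$ at good places. At $\Sigma_\infty$ take functions that correspond under $\iota$, with $\hat\Phi_\infty^{\rm tw}\ge0$ compactly supported and positive at $y$. Rational points are discrete in the adeles. So if this support is small enough, $\Delta_y$ is the only rational point of $\Delta(\operatorname{supp}\hat\Phi)$, on either side.

*Step 4: Poisson summation.* Put $\bar H=H^1/\mathbb G_m$, the quotient by the scalars acting trivially. For $h\in\bar H(\mathbb A)$,
$$\sum_{g\in W(k)}\Phi(hg)=\sum_{g\in W(k)}\hat\Phi(h^{-t}g).$$
Only elliptic $g$ contribute to either sum.

Both sums are absolutely integrable over $\bar H(\mathbb A)/\bar H(k)$. To see this, let $g$ be elliptic and let $\lambda$ be a $k$-cocharacter of $\bar H$ such that $\lim_{t\to0}\lambda(t)g$ exists. The limit is elliptic and fixed by $\lambda$. Its stabilizer $L^\times/\mathbb G_m$ is anisotropic, so $\lambda$ is trivial. Hence, for a maximal split torus, $0$ lies in the interior of the convex hull of the weights occurring in $g$.

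By reduction theory we may take $h$ to be an element of a fixed compact set times an element $b$ of this torus at $\Sigma_\infty$ (positive real and diagonally embedded, for number fields). The relevant $g$ lie in a fixed lattice, so their nonzero weight components are bounded below. Thus $\|bg\|\gg\|b\|^\epsilon$ for some $\epsilon>0$. We also have $\|bg\|\gg\|b\|^{-c}\|g\|$ for some $c$. Rapid decay now gives the asserted convergence.

Integrating against $\eta$ and unfolding gives, on each side,
$$\sum_\Delta\tau(\Delta)\prod_v\mathcal O(\Delta,\Phi_v)=\tau(\Delta_y)\prod_v\mathcal O(\Delta_y,\hat\Phi_v).\tag{5.2}$$
Here $\tau(\Delta)=\operatorname{vol}(\mathbb A_L^\times/\mathbb A^\times L^\times)$, and the sum is over the elliptic $\Delta$ that occur over $k$.

*Step 5: comparison.* If a rational elliptic $\Delta$ occurs on the twisted side at every place, then it occurs over $k$. Indeed, $\delta$ occurs by (F1) and the Hasse principle for quaternion algebras. So $\Delta=\lambda\Delta_g$ with $g$ rational and $\lambda$ everywhere locally a product of norms from $k_1$ and $k_2$. The Hasse–Minkowski theorem for $N_{k_1/k}\perp-\lambda N_{k_2/k}$ shows that $\lambda$ is globally such a product.

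The functions $\Phi_v$ match at every place, so the two left sides of (5.2) are equal. On the right sides, the factors at good places are equal and positive, and their product is finite and nonzero. The factors at $\Sigma_\infty$ are positive and agree up to a fixed constant. Cancelling these, and using $a_v\neq0$, we obtain
$$\mathcal O^{\rm tw}(\Delta_{y_0},\hat f)=c_0\,\mathcal O^{\rm sp}(\Delta_{y_0},\hat f),$$
where $c_0$ depends on neither $f$ nor $y_0$.

By Theorem 4.2 we may take $f=\mathbf 1$. The lowest-degree part of $\hat{\mathbf 1}$ is a nonzero multiple of some $1_{\pi^jK}$, by (5.3) below. A second application of Theorem 4.2 gives $c_0=1$. Lemma 5.1 covers the $\Delta$ that do not occur on the twisted side. ∎

### 5.3. Proof of Theorem B

Take an additive character of conductor $O$, and put $N=2n$. The formula $f^\sharp(g)=|\det g|^{-N}f(g^{-1})$ defines an involutive automorphism of $\mathcal H$. For spherical $\Phi$ we have $\widehat{f*\Phi}=f^\sharp*\hat\Phi$.

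Scale the Satake variables $y_1,\dots,y_N$ so that $1_{W(O)}$ has transform $\prod_i(1-y_i)^{-1}$. Then $\sharp$ acts by $y_i\mapsto(qy_i)^{-1}$. Since $1_{W(O)}$ is self-dual, $\hat{\mathbf 1}$ has Satake transform
$$\prod_i\frac{1-(qy_i)^{-1}}{1-y_i}=\frac{(-q)^{-N}}{y_1\cdots y_N}\exp\Big(\sum_{j\ge1}\frac{1-q^j}{j}\,(y_1^j+\dots+y_N^j)\Big).\tag{5.3}$$
Let $\Theta_j$ be its part of degree $j$. Then $\Theta_{-N}$ is a nonzero multiple of $1_{\pi^{-1}K}$. The $\Theta_j$ and $1_{\pi K}$ generate all power sums, so they generate the algebra $\mathcal H$.

Let $\mathcal H'\subset\mathcal H$ be the graded subspace of functions that match themselves. It is stable under multiplication by $1_{\pi^{\pm1}K}$, and it contains $\mathbf 1$ by Theorem 4.2. For homogeneous $f\in\mathcal H'$, Proposition 5.3 gives $f^\sharp*\Theta_j\in\mathcal H'$ for all $j$. Taking $j=-N$ shows that $\mathcal H'$ is stable under $\sharp$. Hence it is stable under multiplication by every $\Theta_j$, and $\mathcal H'=\mathcal H$. ∎

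## 6. Proof of Theorem A

First let $\mathbb X$ be connected. The invariant $\delta$ of $\beta$ is then irreducible with $\kappa(\delta)$ odd. By (F1), $\operatorname{Res}(\delta,\delta_g)\ne0$ for every $g\in G$ on the twisted side.

We work over $O_{\breve F}$, which gives the same intersection schemes as in [LM]. For $i=1,2$, let $Z_i$ be a connected component of $Z(\beta_i)$. Let $\mathcal M_i$ be the component of $\mathcal M$ containing it, with closed point $\mathbb X_i$. Let $c$ be the height of the framing quasi-isogeny $\rho:\mathbb X_1\to\mathbb X_2$.

**Proposition 6.1 (Li, Howard–Li).** *For $f$ of degree $c$, the intersection number of $Z_1$ and $Z_2$ through the correspondence of $f$ is*
$$\int_Gf(g)\,|\operatorname{Res}(\delta,\delta_g)|^{-1}d^*g .$$

For $f=\mathbf 1$ this is [HL, Thm. A], and Hecke correspondences are treated in [Li1]. We recall Li's argument in order to cover all cases in the present normalization.

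*Proof.* After translating by a power of $\pi$, we may assume that $f$ is the characteristic function of an integral double coset, made up of $\deg f$ cosets. An element $g$ of it gives lattices $\Lambda_1\subset\Lambda_2$ with $[\Lambda_2:\Lambda_1]=c$.

Let $\mathcal M_i(m)$ and $Z_i(m)$ be the covers with Drinfeld level $\pi^m$, for $O$ and $O_{E_i}$ respectively. By [Dr, §4] they are regular, with the coordinates of the level structure as parameters. They are finite flat of degrees $a(m)=|GL_{2n}(O/\pi^m)|$ and $a_i(m)=|GL_n(O_{E_i}/\pi^m)|$. Dividing by the image of $\Lambda_2/\Lambda_1$ gives a finite flat map $t_g:\mathcal M_1(m+c)\to\mathcal M_2(m)$. Let $\ell(g)$ be the length of $Z_1(m+c)\cap t_g^{-1}Z_2(m)$.

We compute $\ell(g)$ for large $m$. Consider the homomorphism
$$\operatorname{Hom}_{O_{E_1}}(\pi^{-m-c}\Lambda_1,\mathbb X_1)\times\operatorname{Hom}_{O_{E_2}}(\pi^{-m}\Lambda_2,\mathbb X_2)\longrightarrow\operatorname{Hom}_O(\pi^{-m}\Lambda_2,\mathbb X_2),\tag{6.1}$$
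given by $(x_1,x_2)\mapsto\rho x_1-x_2$. By [LM, Prop. 4.5], the analogous map formed with the three lattices $\Lambda_1,\Lambda_2,\Lambda_1$ is an isogeny of degree $q^{2nc}|\operatorname{Res}(\delta,\delta_g)|^{-1}$. This is proved there for regular $\delta_g$ and extends by continuity. Changing the lattices multiplies the degree by $q^{2n^2c}q^{-2nc}$. So (6.1) has degree $q^{2n^2c}|\operatorname{Res}(\delta,\delta_g)|^{-1}$.

Choose $l$ larger than all these degrees. Let $\mathfrak m$ be the maximal ideal of $Z_1(m+c)\times Z_2(m)$. For $m\gg l$, the maximal ideal of $Z_1(c)\times Z_2$ maps into $\mathfrak m^l$. Modulo $\mathfrak m^l$, the formal modules and the quotient isogeny are therefore constant, and the level coordinates satisfy no further relations. So modulo $\mathfrak m^l$ the intersection is the kernel of (6.1). This has length less than $l$, and Nakayama's lemma gives
$$\ell(g)=q^{2n^2c}|\operatorname{Res}(\delta,\delta_g)|^{-1}.$$
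Both subschemes of $\mathcal M_1(m+c)$ are cut out by regular sequences, so $\ell(g)$ is their intersection number.

Two identities of cycles can be checked on generic fibres. First, the pullback of $Z_i$ to $\mathcal M_i(m)$ is $a_i(m)^{-1}$ times the sum of the $GL_{2n}(O/\pi^m)$-translates of $Z_i(m)$. Second, $\mathcal M_1(m+c)$ pushes forward to $a(m+c)/\deg f$ times the correspondence of $f$. By the projection formula, the desired intersection number is
$$\deg f\cdot\frac{a(m)}{a_1(m+c)\,a_2(m)}\cdot\mathbb E_{g\in\operatorname{supp}f}\,\ell(g).$$
Finally, $a_1(m+c)=q^{2n^2c}a_1(m)$ and $a(m)/(a_1(m)a_2(m))=\operatorname{vol}(K,d^*g)$. ∎

*Proof of Theorem A.* Write $\operatorname{Int}^\natural(\beta,f)$ for the right side of the theorem. We may assume $f$ homogeneous.

Suppose $\mathbb X$ is connected. The components of $\mathcal M$ are indexed by height, and a generator of $\Gamma$ shifts the height by $\pm2d_L$. The cycle $Z(\beta_1)$ has one component at every second height, so it has $d_L$ components modulo $\Gamma$.

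If $E_2$ is ramified, $Z(\beta_2)$ has one component at every height. If $E_2$ is unramified, exactly one of $Z(\beta_2)$ and $Z(\beta_2\circ\sigma_2)$ has a component at each height. Passing from $\beta$ to $\bar\beta$ replaces $w$ by $t-w$. The substitution $g\mapsto\sigma_2g$ has the same effect on $\delta_g$, so the integral in Proposition 6.1 is the same for $\beta$ and $\bar\beta$.

Applying Proposition 6.1 with Lemma 2.1, then Theorem B, then Theorem 3.2, we find
$$\operatorname{Int}^\natural(\beta,f)=d_L\int\frac{\operatorname{Orb}^{\rm tw}(\delta',f)}{|\operatorname{Res}(\delta,\delta')|}\,d\mu_n=d_L\int\frac{\operatorname{Orb}^{\rm sp}(\delta',f)}{|\operatorname{Res}(\delta,\delta')|}\,d\mu_n=\partial\operatorname{Orb}(\delta,f).$$

For general $\mathbb X$, let $\beta^0,\beta^1$ be the connected and étale parts of $\beta$, with invariants $\delta^0,\delta^1$. In the notation of (F2), [LM, Thm. 3.12] states that
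$$\operatorname{Int}(\beta,f)=|\operatorname{Res}(\delta^0,\delta^1)|^{-1}\sum_i\operatorname{Int}(\beta^0,f_i^0)\operatorname{Orb}(\beta^1,f_i^1).$$
Passing to $\bar\beta$ changes neither the absolute value of the resultant nor the last factor. So the same identity holds for $\operatorname{Int}^\natural$. Differentiating (F2), and using $\operatorname{Orb}^{\rm sp}(\delta^0,f_i^0)=0$, gives
$$\partial\operatorname{Orb}(\alpha,f)=|\operatorname{Res}(\delta^0,\delta^1)|^{-1}\sum_i\partial\operatorname{Orb}(\delta^0,f_i^0)\operatorname{Orb}^{\rm sp}(\delta^1,f_i^1).$$
The two expressions agree by the connected case and Theorem B. ∎

**Remark.** The conjectures also allow $E_2$ to be the unramified extension. This case is covered. Exchanging $E_1$ and $E_2$ replaces $f$ by $f^\vee$. Passing to dual lattices shows that $\operatorname{Orb}^{\rm tw}(\delta,f^\vee)=\operatorname{Orb}^{\rm tw}(\delta,f)$, and the formulas above then give the same invariance for $\operatorname{Int}^\natural$.
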